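\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\parag}[1]{\par\vspace{2mm}\noindent{\bf #1} }
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An Asymptotic Formula for Sums of Transcendental Dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\lambda$ be transcendental. We prove that the minimum size of $A+\lambda\cdot A$, over all sets $A$ of $n$ real numbers, is $(1+o(1))\,n e^{\sqrt{2\log n}}$.
This gives an asymptotically exact answer to a problem of Konyagin and \L aba.
For $k$ algebraically independent dilates, we show that the minimum is $n\exp\big((c_k+o(1))(\log n)^{k/(k+1)}\big)$, with an explicit constant $c_k$.
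\end{abstract}

\section{Introduction}

A basic question of Additive Combinatorics is how small a \emph{sum of dilates}
\[ A+\lambda\cdot A=\{a+\lambda a' :\ a,a'\in A\} \]
can be, where $\lambda\in\RR$ is fixed and $A$ is a set of $n$ real numbers.
When $\lambda$ is algebraic, the minimum is linear in $n$.
The leading coefficient was found by Bukh \cite{Bukh} for rational $\lambda$.
For general algebraic $\lambda$ it was conjectured by Krachun and Petrov \cite{KP} and established by Conlon and Lim \cite{CL25}.

This paper concerns the transcendental case, which Konyagin and \L aba \cite{KL} introduced while studying distance sets in polygonal norms.
Fix a transcendental $\lambda\in\RR$, and let $f(n)$ be the minimum of $|A+\lambda\cdot A|$ over all sets $A$ of $n$ reals.
All logarithms below are natural.

An arithmetic progression is a poor choice here, since it gives $|A+\lambda\cdot A|=n^2$.
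A better choice is the projected cube
\[ A=\left\{a_0+a_1\lambda+\cdots+a_{D-1}\lambda^{D-1} :\ a_i\in\{0,\ldots,m-1\}\right\}, \]
for which $|A|=m^D$ and $|A+\lambda\cdot A|=m^2(2m-1)^{D-1}$.
Taking $m=2^D$ yields, for infinitely many $n$,
\[ f(n)\le n e^{2\sqrt{\log 2}\sqrt{\log n}}, \qquad \text{where } 2\sqrt{\log 2}\approx 1.665. \]
An example of this kind appears in \cite{KL}, along with the lower bound $f(n)=\Omega(n\log n/\log\log n)$.
Progress on Freiman's theorem raised the lower bound to $n(\log n)^{4/3-o(1)}$ (Sanders \cite{San08}), to $n(\log n)^{c\log\log n}$ (Schoen \cite{Schoen}), and to $ne^{(\log n)^c}$ (Sanders \cite{San12}).
The strongest previous bound that we are aware of is due to Conlon and Lim \cite{CL23}, who proved that
\begin{equation}\label{eq:CL}
f(n)\ge n e^{c\sqrt{\log n}}
\end{equation}
for a small constant $c>0$.
The upper and lower bounds thus differ by a factor of $e^{\Theta(\sqrt{\log n})}$.
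We improve both, and reduce this factor to $1+o(1)$.

\begin{theorem}\label{th:Main}
As $n\to\infty$, we have
\[ f(n)=\left(1+O\left(\frac{(\log\log n)^3}{\sqrt{\log n}}\right)\right) n e^{\sqrt{2\log n}}. \]
\end{theorem}

In particular, cubes are not optimal.
The upper bound comes from a box whose side lengths are proportional to a row of Pascal's triangle.

\parag{Several dilates.}
Let $\lambda_1,\ldots,\lambda_k\in\RR$ be algebraically independent.
Let $f_k(n)$ be the minimum of $|A+\lambda_1\cdot A+\cdots+\lambda_k\cdot A|$ over all sets $A$ of $n$ reals, so that $f_1=f$.
The bound \eqref{eq:CL} also applies to $f_k(n)$, but for $k\ge2$ the correct power of $\log n$ is larger.

\begin{theorem}\label{th:Several}
Fix $k\ge 1$ and set $\mu_k=\frac1{k!}\left(\frac12+\frac13+\cdots+\frac1{k+1}\right)$. Then
\[ f_k(n)=n\exp\left(\left((k+1)\mu_k^{1/(k+1)}+o(1)\right)(\log n)^{k/(k+1)}\right). \]
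\end{theorem}

\parag{The approach.}
Our starting point is the work of Fish, Lund, and Sheffer \cite{FLS} on difference sets with local properties.
They project a hypercube generically onto a line, and show that any two subsets $Q_1,Q_2$ of the image satisfy
\begin{equation}\label{eq:FLS}
|Q_1-Q_2|\ge (|Q_1||Q_2|)^{\log_4 3}.
\end{equation}
They only need the case $Q_1=Q_2$.
Allowing two unrelated sets is what lets them slice off one coordinate at a time, and so reduce to a one-dimensional inequality.
An equivalent form of \eqref{eq:FLS} goes back to Woodall \cite{Woodall} and to Hajela and Seymour \cite{HS}.
For larger cubes, see \cite{BDFKK} and the sharp result of Gon\c calves and Radchenko \cite{GR}.

Evaluating integer polynomials at $\lambda$ is also a generic projection, and multiplication by $\lambda$ lifts to a shift of the coordinates.
We forget that the summands are shifts of each other, and prove two inequalities by slicing.
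Lemma \ref{le:Long} is exact for boxes, and we use it for the long directions of a set.
Lemma \ref{le:Short} is an entropy analogue of \eqref{eq:FLS}, and we use it for the short directions.
The main difficulty is that a direction can be long on one part of the set and collapsed on another.
We show that the sums between such parts more than compensate for the resulting loss.

Several other ingredients are borrowed.
The reduction to down-sets in Lemma \ref{le:Lift} follows \cite{CL23,KP}.
Lemma \ref{le:Long} is a discrete form of Knothe's proof of the Brunn--Minkowski inequality \cite{Knothe}, with an added cube as in Green and Tao \cite{GT}.
Section \ref{sec:Several} adapts Gromov's transport proof of the anisotropic isoperimetric inequality (see \cite{FMP}).

\section{The construction}\label{sec:Const}

We write $\NN=\{0,1,2,\ldots\}$ and $L=\sqrt{2\log n}$, and assume throughout that $n$ is sufficiently large.
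For a probability vector $p$, let $h(p)=-\sum_j p_j\log p_j$.
For $q\in[0,1]$, we abbreviate $h(q)=h(q,1-q)$.

Let $\Gamma_D$ be the set of $y=(y_0,\ldots,y_k)\in\NN^{k+1}$ whose coordinates sum to $D$, and set
\[ \kappa_k(D)=\sum_{y\in\Gamma_D}h(y/D). \]
We identify probability vectors $(p_0,\ldots,p_k)$ with points $(p_1,\ldots,p_k)$ of the standard simplex $K\subset\RR^k$.
Then
\[ \int_K h=\frac{k+1}{(k-1)!}\int_0^1(-x\log x)(1-x)^{k-1}dx=\mu_k, \]
so $\kappa_k(D)=(\mu_k+o(1))D^k$.
For $k=1$ we need a finer estimate.

\begin{claim}\label{cl:Kappa}
For every integer $D\ge1$, we have $0\le \frac D2-\kappa_1(D)\le\frac{4+\log D}{6D}$.
Consequently, for $M\ge 2$,
\begin{equation}\label{eq:Optimize}
\frac MD+\kappa_1(D)\ge\sqrt{2M}-O\left(\frac{\log M}{\sqrt M}\right).
\end{equation}
\end{claim}
\begin{proof}
The number $\kappa_1(D)/(2D)$ is the trapezoid approximation, with step $1/D$, to $\int_0^1(-x\log x)\,dx=1/4$.
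By concavity, it is an underestimate.
The error is $1/(4D^2)$ on $[0,1/D]$.
For $s\ge1$, the second derivative shows that the error on $[s/D,(s+1)/D]$ is at most $1/(12sD^2)$.
Summing these errors gives the first assertion.

If $D\le\sqrt M/2$, then $M/D\ge\sqrt{2M}$.
Otherwise, \eqref{eq:Optimize} follows from the first assertion and $M/D+D/2\ge\sqrt{2M}$.
\end{proof}

\begin{lemma}\label{le:Upper}
The upper bounds of Theorems \ref{th:Main} and \ref{th:Several} hold.
\end{lemma}
\begin{proof}
Write $\lambda^y=\lambda_1^{y_1}\cdots\lambda_k^{y_k}$, and let $\binom Dy$ denote a multinomial coefficient.
Given $D\ge2$, define $t>0$ by $\prod_{y\in\Gamma_{D-1}}t\binom{D-1}{y}=n$.
Set
\[ P=\Bigg\{\sum_{y\in\Gamma_{D-1}}a_y\lambda^y :\ a_y\in\ZZ,\ 0\le a_y<t\binom{D-1}{y}\Bigg\}. \]
By algebraic independence, $|P|\ge n$.
By Pascal's rule, every element of $P+\lambda_1\cdot P+\cdots+\lambda_k\cdot P$ has the form $\sum_{y\in\Gamma_D}b_y\lambda^y$ with integers $0\le b_y<t\binom Dy$.
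Taking any $n$ elements of $P$, we get $f_k(n)\le\prod_{y\in\Gamma_D}\big(t\binom Dy+1\big)$.

For $y\in\Gamma_D$ with $y_j>0$, let $y^{(j)}$ be obtained by decreasing $y_j$ by one.
Since $\binom{D-1}{y^{(j)}}=\frac{y_j}D\binom Dy$, we have
\[ \log\left(t\binom Dy\right)=h(y/D)+\sum_{j:\,y_j>0}\frac{y_j}{D}\log\left(t\binom{D-1}{y^{(j)}}\right). \]
When we sum over $y$, each $x\in\Gamma_{D-1}$ receives total weight $\sum_j(x_j+1)/D=1+k/D$. Thus,
\begin{equation}\label{eq:Pascal}
\sum_{y\in\Gamma_D}\log\left(t\binom Dy\right)=\left(1+\frac kD\right)\log n+\kappa_k(D).
\end{equation}
All but $k+1$ of the coefficients $\binom Dy$ are at least $D$, so their reciprocals sum to $O_k(D^{k-1})$. Hence,
\begin{equation}\label{eq:UpperGeneral}
\log\frac{f_k(n)}n\le\frac{k\log n}{D}+\kappa_k(D)+O_k\left(\frac{D^{k-1}}t\right).
\end{equation}

For $k=1$, take $D=\lfloor L-\log L\rfloor$.
Dividing the product over $\Gamma_D$ by the product over $\Gamma_{D-1}$, and using \eqref{eq:Pascal} and Claim \ref{cl:Kappa}, gives
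\[ t\cdot\frac{D^D}{D!}=\exp\left(\frac{\log n}D+\kappa_1(D)\right)\ge e^{L-1}. \]
As $D^D/D!\le e^D$, we get $t\ge L/e$.
The right side of \eqref{eq:UpperGeneral} is then at most
\[ L+\frac{(L-D)^2}{2D}+O(1/L)=L+O\left(\frac{\log^2L}{L}\right). \]

For general $k$, the bound $\binom Dy\le e^{Dh(y/D)}$ implies $\sum_{y\in\Gamma_{D-1}}\log\binom{D-1}y\le(\mu_k+o(1))D^{k+1}$.
We may therefore choose $D=(1-o(1))(\log n/\mu_k)^{1/(k+1)}$ so that $t\ge1$.
Substituting this into \eqref{eq:UpperGeneral} completes the proof.
\end{proof}

\section{Lifting and slicing}\label{sec:Tools}

We work with finitely supported integer vectors $x=(x_i)_{i\in\ZZ^k}$, whose indices are ordered lexicographically.
Let $e_1,\ldots,e_k$ be the standard basis of $\ZZ^k$, let $e_0=0$, and define shifts by $(\sigma_jx)_i=x_{i-e_j}$.
A set $B$ of non-negative vectors is a \emph{down-set} if $x\in B$ and $0\le x'\le x$ (coordinatewise) imply $x'\in B$.
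A sum of down-sets is a down-set.
All of our sets are finite, so only finitely many coordinates are ever relevant.

\begin{lemma}\label{le:Lift}
There is a down-set $B$ with $|B|=n$ and $|\sigma_0B+\cdots+\sigma_kB|\le f_k(n)$.
\end{lemma}
\begin{proof}
Let $A$ attain $f_k(n)$ and let $F=\QQ(\lambda_1,\ldots,\lambda_k)$.
Since $F$ is infinite, some $F$-linear functional $\psi$ on the $F$-span of $A$ is injective on $A$.
After clearing denominators, $\psi(A)\subset\ZZ[\lambda_1,\ldots,\lambda_k]$.
The set $B'$ of coefficient vectors of $\psi(A)$ satisfies $|B'|=n$ and $|\sum_j\sigma_jB'|\le f_k(n)$.

The \emph{$i$-compression} of a set replaces its intersection with each line in direction $i$ by the initial segment of $\NN$ of the same size.
Non-empty finite sets of integers satisfy $|E_0+\cdots+E_k|\ge\sum_j|E_j|-k$, with equality for initial segments.
Thus, compressing all of the summands does not increase the size of a sumset.
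Also, an $i'$-compressed set remains so after an $i$-compression, since its sections in direction $i$ are nested along direction $i'$.

Compress the sets $\sigma_jB'$ in all of the relevant coordinates, in increasing order.
This order is translation invariant, and compressing an identically zero coordinate has no effect.
The resulting sets are therefore the shifts $\sigma_jB$ of a single down-set $B$.
\end{proof}

Let $\HH$ denote Shannon entropy.
By Jensen's inequality, any random variable $\zeta$ and non-negative weights $w_s$ satisfy
\begin{equation}\label{eq:Gibbs}
\log\sum_sw_s\ge\HH(\zeta)+\EE\log w_\zeta.
\end{equation}
In particular, for a probability vector $p$, a number $\theta\in[0,1]$, and reals $a_j$ and $\tau$,
\begin{equation}\label{eq:Gibbs2}
\log\sum_je^{a_j}\ge\sum_jp_ja_j+h(p)\qquad\text{and}\qquad h(\theta)\le\tau\theta+e^{-\tau}.
\end{equation}

For a finite non-empty $P\subset\ZZ^d$, set $\alpha_i(P)=\HH(X_i\mid X_{<i})$, where $X$ is uniform on $P$.
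Then $\sum_i\alpha_i(P)=\log|P|$.
When $P$ is a box, the numbers $\alpha_i(P)$ are the logarithms of its side lengths.
For a set $J$ of indices, $\{0,\ldots,k\}^J$ denotes the set of vectors with entries in $\{0,\ldots,k\}$ that vanish outside of $J$.

\begin{lemma}\label{le:Long}
Let $P_0,\ldots,P_k\subset\ZZ^d$ be finite and non-empty, and let $J\subseteq\{1,\ldots,d\}$.
Set
\[ G_i=\log\sum_{j=0}^ke^{\alpha_i(P_j)}\quad\text{for }i\in J,\qquad G_i=\max_{0\le j\le k}\alpha_i(P_j)\quad\text{for }i\notin J. \]
Then $\log\left|P_0+\cdots+P_k-\{0,\ldots,k\}^J\right|\ge\sum_iG_i$.
\end{lemma}
\begin{proof}
After a translation, we may instead consider $Q=P_0+\cdots+P_k+\{0,\ldots,k\}^J$.
We use induction on $d$, the case $d=0$ being trivial.

Let $\xi_j$ be distributed as the first coordinate of a uniform point of $P_j$.
We first couple $\xi_0,\ldots,\xi_k$ with an integer random variable $\zeta$ such that $\HH(\zeta)\ge G_1$.
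If $1\notin J$, we take the $\xi_j$ to be independent and let $\zeta=\sum_j\xi_j$.

If $1\in J$, split $[0,1)$ into consecutive intervals of lengths $\Pr[\xi_j=x]$, in increasing order of $x$.
Let $u_j$ map the interval of $x$ linearly and increasingly onto $[x,x+1)$.
For a uniform $s\in[0,1)$, we set $\xi_j=\lfloor u_j(s)\rfloor$ and $\zeta=\lfloor u(s)\rfloor$, where $u=\sum_ju_j$.
Then $\zeta-\sum_j\xi_j\in\{0,\ldots,k\}$ and $\EE\log u_j'(s)=\HH(\xi_j)=\alpha_1(P_j)$.
Let $\pi$ be the mass function of $\zeta$.
Since $u$ is strictly increasing and piecewise linear,
\[ 1=\int_\RR\pi(\lfloor z\rfloor)\,dz\ge\EE\left[\pi(\zeta)u'(s)\right]. \]
Jensen's inequality now gives $\HH(\zeta)\ge\EE\log\sum_ju_j'(s)$.
This is at least $G_1$, since the function $\log\sum_je^{a_j}$ is convex.

Let $P_j(x)$ and $Q(x)$ be the slices of $P_j$ and $Q$ with first coordinate $x$.
In both cases,
\[ Q(\zeta)\supseteq P_0(\xi_0)+\cdots+P_k(\xi_k)+\{0,\ldots,k\}^{J\setminus\{1\}}. \]
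For $i\ge2$ we have $\EE\,\alpha_i(P_j(\xi_j))=\alpha_i(P_j)$, and both of the functions that define $G_i$ are convex.
The induction hypothesis thus gives $\EE\log|Q(\zeta)|\ge\sum_{i\ge2}G_i$.
We finish by applying \eqref{eq:Gibbs} with $w_x=|Q(x)|$.
\end{proof}

A finitely supported random vector in $\NN^d$ is \emph{decreasing} if its mass function is non-increasing in every coordinate.
A uniform point of a down-set is decreasing.
The property is preserved by taking marginals and by conditioning on the values of some of the coordinates.
The following claim also follows from a general result of Green, Manners, and Tao \cite{GMT}. We include a direct proof.

\begin{claim}\label{cl:OneDim}
There is a constant $0<c_0\le1$ with the following property.
Let $\xi,\eta\in\NN$ be independent and decreasing, with entropies $a$ and $b$.
Then $\delta=\HH(\xi+\eta)-(a+b)/2$ satisfies
\[ \delta\ge|a-b|/2\qquad\text{and}\qquad\delta\ge c_0\min\{a+b,1\}. \]
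\end{claim}
\begin{proof}
The first bound holds since $\HH(\xi+\eta)\ge\max\{a,b\}$.
For the second, set $\eps=\Pr[\xi\ne0]$, $\eps'=\Pr[\eta\neq0]$, and $\eps_0=e^{-36}$.
By symmetry, we may assume that $\eps'\le\eps$.

Suppose that $\eps'\ge\eps_0$.
Let $s$ be minimal with $u=\Pr[\xi\le s]\ge1/3$.
If $s=0$ then $u\le1-\eps_0$.
Otherwise $u<2/3$, since $\xi$ is decreasing.
Similarly, there is $s'$ with $v=\Pr[\eta\le s']\in[1/3,1-\eps_0]$.
Let $E$ be the event $\xi+\eta\le s+s'$.
Set $x=\Pr[E\mid\xi\le s,\eta>s']$ and $y=\Pr[E\mid\xi>s,\eta\le s']$.
Then
\begin{align*}
\Pr[E\mid\xi\le s]-\Pr[E\mid\xi>s]&=v(1-y)+(1-v)x,\\
\Pr[E\mid\eta\le s']-\Pr[E\mid\eta>s']&=u(1-x)+(1-u)y.
\end{align*}
These expressions sum to at least $2\eps_0$.
Hence, $E$ has covariance at least $\eps_0^3$ with one of the events $\xi\le s$ and $\eta\le s'$.
By Pinsker's inequality, one of $\xi,\eta$ has mutual information at least $2\eps_0^6$ with $\xi+\eta$.
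These two mutual informations sum to $2\delta$, so $\delta\ge\eps_0^6$.

Now suppose that $\eps'<\eps_0$.
We may assume that $\pi=\Pr[\xi+\eta\ne0]$ is positive, and we note that $\pi\le2\eps$.
If $\xi+\eta=0$ then $\eta=0$, and if $\eta=0$ then $\xi+\eta$ determines $\xi$.
By first revealing whether $\eta=0$, and using $h(q)\le2\sqrt q$, we get
\[ \HH(\xi\mid\xi+\eta)\le\pi h(\eps'/\pi)+\eps'a\le3\sqrt{\eps\eps'}+\eps_0a. \]
We have $a\ge-\log(1-\eps)\ge\eps$ and $b\ge h(\eps')\ge36\eps'$, so $3\sqrt{\eps\eps'}\le(a+b)/4$.
Therefore, $\delta=(a+b)/2-\HH(\xi\mid\xi+\eta)\ge(a+b)/5$.
\end{proof}

\begin{lemma}\label{le:Short}
Let $V,V'\in\NN^d$ be independent and decreasing.
Suppose that every coordinate of $V$ and of $V'$ has entropy at most $t$, where $t\ge1$. Then
\[ \HH(V+V')\ge\left(\frac12+\frac{c_0}{16t}\right)\left(\HH(V)+\HH(V')\right). \]
\end{lemma}
\begin{proof}
By the chain rule, $\HH(V+V')\ge\sum_i\HH(V_i+V_i'\mid V_{<i},V'_{<i})$.
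Fix $i$, and apply Claim \ref{cl:OneDim} after conditioning on the values of $V_{<i}$ and $V'_{<i}$.
The resulting entropies $a$ and $b$ are independent random variables, each of mean at most $t$.

Whenever $b\le2t$, we have $\delta\ge c_0a/(4t)$.
This follows from the first bound of the claim when $a\ge4t$, and from the second when $a<4t$.
The event $b\le2t$ has probability at least $1/2$ and is independent of $a$, so $\EE\delta\ge c_0\EE a/(8t)$.
By symmetry, $\EE\delta\ge c_0(\EE a+\EE b)/(16t)$.
Summing over $i$ proves the lemma.
\end{proof}

For the rest of the paper, $B$ is the down-set from Lemma \ref{le:Lift}, $C=\sigma_0B+\cdots+\sigma_kB$, and $X$ is uniform on $B$.
We measure the length of $B$ in direction $i$ by
\[ \ell_i=\EE\log(X_i+1). \]
Given a function $W$ of $X$, let $B_w$ be the part of $B$ on which $W=w$.
We write $\alpha_i(w)=\alpha_i(B_w)$ and
\[ \bar\alpha_i=\EE\,\alpha_i(W)=\HH(X_i\mid X_{<i},W),\qquad\text{so that}\qquad\sum_i\bar\alpha_i=\log n-\HH(W). \]

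\begin{claim}\label{cl:Lengths}
We have $\sum_i\ell_i\le\log n$ and $\HH(X_i)\le2\ell_i+1$.
If $W$ depends on the coordinate $X_i$ only through whether $X_i=0$, then $\bar\alpha_i\ge\ell_i-1$.
\end{claim}
\begin{proof}
Given the other coordinates, $X_i$ is uniform on an initial segment of size at least $X_i+1$.
Thus, $\HH(X_i\mid X_{\ne i})\ge\ell_i$.
This implies the first assertion.
It also implies the third, since revealing whether $X_i=0$ decreases entropy by at most $\log2$.
The second assertion follows from \eqref{eq:Gibbs} with $w_s=(s+1)^{-2}$.
\end{proof}

\section{The lower bound}\label{sec:Lower}

In this section $k=1$ and $\sigma=\sigma_1$, so $C=B+\sigma B$.

\begin{lemma}\label{le:Lower}
$\log|C|\ge\log n+L-O\left((\log L)^3/L\right)$.
\end{lemma}
\begin{proof}
Set $T=9\log L$.
Consider the maximal intervals of indices on which $\ell_i>T$.
We call such an interval a \emph{block} if it contains an index with $\ell_i>200T^2$.
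Let $m$ be the number of blocks and let $I$ be their union.
By Claim \ref{cl:Lengths}, we have $|I|\le L^2$, and
\begin{equation}\label{eq:Outside}
\HH(X_i)\le600T^2\ \text{ for }i\notin I,\qquad \HH(X_i)\le3T\ \text{ for $i\notin I$ adjacent to a block.}
\end{equation}

Let $X'$ be an independent copy of $X$, and set $\gamma=c_0/(4800T^2)$.
If $m=0$, then Lemma \ref{le:Short} gives $\log|C|\ge\HH(X+\sigma X')\ge(1+\gamma)\log n\ge\log n+L$.
We may thus assume that $m\ge1$.

An index $i$ is \emph{interior} if $i-1,i,i+1\in I$.
Let $U=(X_i)_{i\notin I}$, let $Z$ be the set of interior indices with $X_i=0$, and let $W=(U,Z)$.
Let $\chi_i$ be the indicator of $i\in Z$, and set $\theta_i=\EE\chi_i$ and $\Theta=\sum_i\theta_i$.
We define $W'$ and $\chi_i'$ from $X'$ in the same way.
Note that $\alpha_i(W)=0$ when $i\notin I$ and when $\chi_i=1$.
By Claim \ref{cl:Lengths}, every $i\in I$ satisfies $\bar\alpha_i\ge T-1$, and every block $R$ satisfies
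\[ M_R:=\sum_{i\in R}\bar\alpha_i\ge200T^2-1. \]

Let $S=\{i :\ i\notin I,\ i-1\notin I\}$.
Let $V$ and $V'$ be the restrictions of $X$ and $\sigma X'$ to $S$.
These are determined by $W$ and $W'$, respectively.
Let $C(v)$ be the set of points of $C$ whose restriction to $S$ is $v$.
By \eqref{eq:Gibbs},
\begin{equation}\label{eq:Split}
\log|C|\ge\HH(V+V')+\EE\log|C(V+V')|.
\end{equation}
We bound the two terms separately, starting with the second.

\parag{The long directions.}
Let $J$ be the random set of indices $i$ such that $i-1$ and $i$ belong to a common block of length at least three, and $\chi_i=\chi'_{i-1}=0$.
For $i\in J$, at least one of $i-1$ and $i$ is interior.
Hence, every point of $B_W+\sigma B_{W'}$ has a positive $i$th coordinate.
Since $C$ is a down-set and $J\cap S=\emptyset$,
\[ B_W+\sigma B_{W'}-\{0,1\}^J\subseteq C(V+V'). \]
By Lemma \ref{le:Long}, we have $\log|C(V+V')|\ge\sum_iG_i$.
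Here $G_i\ge0$ is formed from the two numbers $\alpha_i(W)$ and $\alpha_{i-1}(W')$.

Consider a block $R=\{a,\ldots,a+D-1\}$ with $D\ge3$.
For $a\le i\le a+D$, set $q_i=(i-a)/D$ and $p_i=1-q_i$.
We claim that
\begin{equation}\label{eq:Pointwise}
\begin{split}
G_i\ge{}&p_i\alpha_i(W)+q_i\alpha_{i-1}(W')+h(q_i)\\
&+\chi_i\left(p_i\alpha_{i-1}(W')-1\right)+\chi'_{i-1}\left(q_i\alpha_i(W)-1\right).
\end{split}
\end{equation}
Suppose first that both indicators vanish.
Then either $i\in J$ and \eqref{eq:Gibbs2} applies, or $i\in\{a,a+D\}$ and $h(q_i)=0$.
If only $\chi_i$ equals one, then $\alpha_i(W)=0$ and the right side is $\alpha_{i-1}(W')+h(q_i)-1\le G_i$.
The case where only $\chi'_{i-1}$ equals one is symmetric.
If both equal one, then the right side is negative.

We take expectations in \eqref{eq:Pointwise} and sum over $a\le i\le a+D$.
In the first line, the coefficient of $\bar\alpha_i$ is $p_i+q_{i+1}=1+1/D$ for every $i\in R$.
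For the second line we use the independence of $W$ and $W'$.
An interior index $i$ contributes
\[ \theta_i\left(p_i\bar\alpha_{i-1}+q_{i+1}\bar\alpha_{i+1}-2\right)\ge(T-3)\theta_i. \]
Together with \eqref{eq:Optimize}, this gives
\begin{equation}\label{eq:Block}
\sum_{i=a}^{a+D}\EE G_i\ge M_R+\sqrt{2M_R}-O\left(\frac{\log M_R}{\sqrt{M_R}}\right)+(T-3)\sum_{i\in R}\theta_i.
\end{equation}
This bound also holds when $D\le2$.
Indeed, such a block has no interior indices, and $G_i\ge p_i\alpha_i(W)+q_i\alpha_{i-1}(W')$ already gives the lower bound $3M_R/2\ge M_R+\sqrt{2M_R}$.

The ranges $a\le i\le a+D$ of different blocks are disjoint, so we may sum \eqref{eq:Block} over the blocks.
Set $M=\sum_RM_R=\log n-\HH(W)$, and let $R_0$ maximize $M_R$.
By concavity,
\[ \sqrt{2M}\le\sqrt{2M_{R_0}}+\sum_{R\ne R_0}\frac{M_R}{\sqrt{2M_{R_0}}}\le\sqrt{2M_{R_0}}+\frac12\sum_{R\ne R_0}\sqrt{2M_R}. \]
It follows that $\sum_R\sqrt{2M_R}\ge\sqrt{2M}+9T(m-1)$.
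Since $M\le\log n$, we also have $\sqrt{2M}\ge LM/\log n=L-2\HH(W)/L$.

Each error term in \eqref{eq:Block} is at most $1$.
When $m\ge2$, these terms sum to at most $T(m-1)$.
When $m=1$, the single error term is $O(\log L/L)$ if $M\ge(\log n)/2$, and is at most $1\le\HH(W)/L$ otherwise.
In every case,
\begin{equation}\label{eq:LongTotal}
\begin{split}
\EE\log|C(V+V')|\ge{}&\log n+L-\left(1+\frac3L\right)\HH(W)\\
&+8T(m-1)+(T-3)\Theta-O\left(\frac{\log L}L\right).
\end{split}
\end{equation}

\parag{The short directions.}
The vector $V$ consists of all of the coordinates of $U$, except for the $m$ that immediately follow a block.
Similarly, $V'$ is a shifted copy of $U$ without the $m$ coordinates that immediately precede a block.
By \eqref{eq:Outside}, both have entropy at least $\HH(U)-3Tm$.
Lemma \ref{le:Short} then implies
\begin{equation}\label{eq:Short1}
\HH(V+V')\ge(1+\gamma)\left(\HH(U)-3Tm\right).
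\end{equation}

We need a second bound, which loses nothing when $m=1$.
Let $a=\min I$, and split $S$ into $S^-=\{i:\ i<a\}$ and $S^+=S\setminus S^-$.
The pair $(X,X'_{<a})$ determines the restriction of $V+V'$ to $S^-$. Thus,
\begin{align*}
\HH(V+V')&\ge\HH\left((V+V')_{S^-}\mid X'\right)+\HH\left((V+V')_{S^+}\mid X,X'_{<a}\right)\\
&=\HH(X_{<a})+\HH\left(V'_{S^+}\mid X'_{<a}\right)=\HH\left(X'_{<a},V'_{S^+}\right).
\end{align*}
The last pair contains every $X_i'$ with $i\notin I$, except for those that immediately precede a block other than the first.
By \eqref{eq:Outside},
\begin{equation}\label{eq:Short2}
\HH(V+V')\ge\HH(U)-3T(m-1).
\end{equation}

Set $\beta=3/(\gamma L)=O(T^2/L)$, and note that $\beta\le1$.
Averaging \eqref{eq:Short1} and \eqref{eq:Short2} with weights $\beta$ and $1-\beta$ gives
\begin{equation}\label{eq:ShortTotal}
\HH(V+V')\ge\left(1+\frac3L\right)\HH(U)-6T(m-1)-6\beta T.
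\end{equation}

\parag{Combining the bounds.}
We have $\HH(W)\le\HH(U)+\HH(Z)$.
Substituting \eqref{eq:LongTotal} and \eqref{eq:ShortTotal} into \eqref{eq:Split} therefore gives
\[ \log|C|\ge\log n+L+(T-3)\Theta-2\HH(Z)-O(T^3/L). \]
Applying \eqref{eq:Gibbs2} with $\tau=T/3$, we get
\[ \HH(Z)\le\sum_{i\in I}h(\theta_i)\le\frac{T\Theta}3+\frac{|I|}{L^3}\le\frac{T\Theta}3+\frac1L. \]
Since $T-3\ge2T/3$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Main}]
Lemma \ref{le:Upper} gives the upper bound.
By Lemmas \ref{le:Lift} and \ref{le:Lower}, we have $f(n)\ge|C|\ge n\exp\left(L-O((\log L)^3/L)\right)$.
Since $L=\sqrt{2\log n}$, this is the asserted lower bound.
\end{proof}

\section{Several dilates}\label{sec:Several}

For general $k$, the linear weights $p_i,q_i$ of the preceding section are replaced with a transport map.
We rely on the following theorem of Brenier \cite{Brenier} and McCann \cite{McCann}.

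\begin{theorem}\label{th:Brenier}
Let $\Omega\subset\RR^k$ be a bounded Borel set of positive volume, and let $K\subset\RR^k$ be a convex body.
There is a convex function $\phi:\RR^k\to\RR$, with $\nabla\phi\in K$ almost everywhere, such that $\nabla\phi$ takes the uniform distribution on $\Omega$ to the uniform distribution on $K$.
The absolutely continuous part of the Hessian of $\phi$ has determinant $\operatorname{vol}(K)/\operatorname{vol}(\Omega)$ almost everywhere in $\Omega$.
\end{theorem}

We also use Pl\"unnecke's inequality: if $|P+Q|\le\nu|P|$, then $|Q+Q|\le\nu^2|P|$ (see \cite[Chapter 6]{TV}).

\begin{proof}[Proof of Theorem \ref{th:Several}]
By Lemmas \ref{le:Upper} and \ref{le:Lift}, the number $\Delta=\log|C|-\log n$ is $O((\log n)^{k/(k+1)})$, and it remains to bound it from below.
Fix an integer $r\ge2$.
Implicit constants may depend on $k$ and $r$, and distances in $\ZZ^k$ are measured in the maximum norm.

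Set $T=(2k+2)\log\log n$ and $I=\{i\in\ZZ^k:\ \ell_i>T\}$.
By Claim \ref{cl:Lengths}, $|I|\le\log n$.
An index is \emph{interior} if all of the indices within distance $1$ of it are in $I$.
It is \emph{deep} if the same holds with distance $r+2$.
An index $i$ is \emph{good} if $i-e_0,\ldots,i-e_k$ are all interior.
Every index within distance $r$ of a deep index is good.

\parag{Most of the entropy is deep.}
Since $0\in B$, we have $B+\sigma_jB\subseteq C$ for $1\le j\le k$.
Lemma \ref{le:Long}, with two sets and $J=\emptyset$, implies that
\[ \sum_i\left|\alpha_i(B)-\alpha_{i-e_j}(B)\right|\le2\Delta. \]
Let $U=(X_i)_{i\notin I}$, and let $(X',U')$ be an independent copy of $(X,U)$.
By Pl\"unnecke's inequality, Claim \ref{cl:Lengths}, and Lemma \ref{le:Short},
\[ \log n+2\Delta\ge\HH(X+X')\ge\HH(U+U')+\HH(X\mid U)\ge\log n+\frac{c_0}{24T}\HH(U). \]
Thus, $\sum_{i\notin I}\alpha_i(B)\le\HH(U)=O(T\Delta)$.

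Join each index that is not deep to an index outside of $I$, by a lattice path of length $O(1)$.
Every index and every lattice edge is used by $O(1)$ of these paths.
The two preceding bounds then give
\begin{equation}\label{eq:Deep}
\sum_{y\text{ not deep}}\alpha_y(B)=O(T\Delta)=o(\log n).
\end{equation}
In particular, deep indices exist.

\parag{Choosing the weights.}
Set $Q_i=i+[0,r)^k$, and let $\Omega$ be the union of the cubes $Q_y$ with $y$ deep.
Apply Theorem \ref{th:Brenier} to $\Omega$ and the standard simplex $K$.
Define $\rho\ge1$ by $\rho^k=\operatorname{vol}(\Omega)/\operatorname{vol}(K)$.
Let $p(i)\in K$ be the average of $\nabla\phi$ over $Q_i$, viewed as a probability vector $(p_0(i),\ldots,p_k(i))$.

Every point of $\Omega$ lies in exactly $r^k$ cubes $Q_i$, and all of these indices $i$ are good.
Since $h$ is concave and non-negative,
\begin{equation}\label{eq:Surface}
\sum_{i\text{ good}}h(p(i))\ge\int_\Omega h(\nabla\phi)=\mu_k\rho^k.
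\end{equation}
Next, set
\[ \omega(y)=\sum_{j=0}^kp_j(y+e_j)=1+\sum_{j=1}^k\left(p_j(y+e_j)-p_j(y)\right). \]
The $j$th term of the last sum is the integral of the function $z\mapsto r^{-k}\int_0^1\mathbf 1_{Q_y}(z-se_j)\,ds$ against the non-negative measure $\partial_j^2\phi$.
This function is non-negative, and equals $r^{-k}$ on $y+(1,r)^k$.
By the AM--GM inequality, the absolutely continuous part of $\sum_j\partial_j^2\phi$ is at least $k/\rho$ almost everywhere in $\Omega$.
Writing $g=(1-1/r)^kk/\rho\le k$, we conclude that
\begin{equation}\label{eq:Divergence}
\omega(y)\ge1\ \text{ for every }y,\qquad\omega(y)\ge1+g\ \text{ for every deep }y.
\end{equation}

\parag{Applying the weights.}
Let $W$ be the set of interior indices $y$ with $X_y=0$.
Set $\theta_y=\Pr[y\in W]$ and $\Theta=\sum_y\theta_y$.
Let $W_0,\ldots,W_k$ be independent copies of $W$, and let $\chi_{i,j}$ be the indicator of $i-e_j\in W_j$.
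Let $J$ be the set of good indices $i$ with $\chi_{i,0}=\cdots=\chi_{i,k}=0$.
For $i\in J$, every point of $\sum_j\sigma_jB_{W_j}$ has $i$th coordinate at least $k+1$.
Thus, $\sum_j\sigma_jB_{W_j}-\{0,\ldots,k\}^J\subseteq C$, and Lemma \ref{le:Long} gives $\log|C|\ge\sum_iG_i$.

Write $a_{i,j}=\alpha_{i-e_j}(W_j)$, with $j$ taken modulo $k+1$.
In analogy with \eqref{eq:Pointwise},
\[ G_i\ge\sum_jp_j(i)a_{i,j}+\mathbf 1_{i\text{ good}}\,h(p(i))+\sum_j\chi_{i,j}\left(p_j(i)a_{i,j+1}-\log(k+1)\right). \]
If all of the $\chi_{i,j}$ vanish, this follows from \eqref{eq:Gibbs2} when $i$ is good, and is immediate otherwise.
If some do not vanish, recall that $\chi_{i,j}=1$ forces $a_{i,j}=0$.
The terms involving the $a_{i,j}$ then form a convex combination of these numbers, and the remaining terms have a non-positive sum.

We take expectations and sum over $i$.
For an interior $y$, each index $y+e_j-e_{j+1}$ is in $I$.
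By independence and Claim \ref{cl:Lengths}, the coefficient of $\theta_y$ is at least $(T-1)\omega(y)-(k+1)\log(k+1)\ge T/2$.
With \eqref{eq:Surface}, this gives
\[ \log|C|\ge\sum_y\omega(y)\bar\alpha_y+\mu_k\rho^k+\frac{T\Theta}2. \]
We have $\sum_y\bar\alpha_y=\log n-\HH(W)$ and $\bar\alpha_y\le\alpha_y(B)$.
By \eqref{eq:Deep} and \eqref{eq:Divergence},
\[ \Delta\ge(1-o(1))g\log n+\mu_k\rho^k+\frac{T\Theta}2-(k+1)\HH(W). \]
Applying \eqref{eq:Gibbs2} with $\tau=\log\log n$ shows that $(k+1)\HH(W)\le T\Theta/2+k+1$.
Set $M=(1-o(1))(1-1/r)^k\log n$, with the same $o(1)$ term as above.
By the AM--GM inequality,
\[ \Delta\ge\frac{kM}\rho+\mu_k\rho^k-O(1)\ge(k+1)\mu_k^{1/(k+1)}M^{k/(k+1)}-O(1). \]
Letting $n\to\infty$ and then $r\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDFKK}
J.~Bourgain, S.~Dilworth, K.~Ford, S.~Konyagin, and D.~Kutzarova,
Explicit constructions of RIP matrices and related problems,
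\emph{Duke Math.\ J.} {\bf 159} (2011).

\bibitem{Brenier}
Y.~Brenier,
Polar factorization and monotone rearrangement of vector-valued functions,
\emph{Comm.\ Pure Appl.\ Math.} {\bf 44} (1991).

\bibitem{Bukh}
B.~Bukh,
Sums of dilates,
\emph{Combin.\ Probab.\ Comput.} {\bf 17} (2008).

\bibitem{CL23}
D.~Conlon and J.~Lim,
Sums of transcendental dilates,
\emph{Bull.\ London Math.\ Soc.} {\bf 55} (2023).

\bibitem{CL25}
D.~Conlon and J.~Lim,
Sums of algebraic dilates,
preprint, 2025.

\bibitem{FMP}
A.~Figalli, F.~Maggi, and A.~Pratelli,
A mass transportation approach to quantitative isoperimetric inequalities,
\emph{Invent.\ Math.} {\bf 182} (2010).

\bibitem{FLS}
S.~Fish, B.~Lund, and A.~Sheffer,
A construction for difference sets with local properties,
\emph{European J.\ Combin.} {\bf 79} (2019).

\bibitem{GR}
F.~Gon\c calves and D.~Radchenko,
Sharp lower bounds for sumsets in hypercubes,
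arXiv:2607.01458.

\bibitem{GMT}
B.~Green, F.~Manners, and T.~Tao,
Sumsets and entropy revisited,
\emph{Random Structures Algorithms} {\bf 66} (2025).

\bibitem{GT}
B.~Green and T.~Tao,
Compressions, convex geometry and the Freiman--Bilu theorem,
\emph{Q.\ J.\ Math.} {\bf 57} (2006).

\bibitem{HS}
D.~Hajela and P.~Seymour,
Counting points in hypercubes and convolution measure algebras,
\emph{Combinatorica} {\bf 5} (1985).

\bibitem{Knothe}
H.~Knothe,
Contributions to the theory of convex bodies,
\emph{Michigan Math.\ J.} {\bf 4} (1957).

\bibitem{KL}
S.~Konyagin and I.~\L aba,
Distance sets of well-distributed planar sets for polygonal norms,
\emph{Israel J.\ Math.} {\bf 152} (2006).

\bibitem{KP}
D.~Krachun and F.~Petrov,
On the size of $A+\lambda A$ for algebraic $\lambda$,
\emph{Mosc.\ J.\ Comb.\ Number Theory} {\bf 12} (2023).

\bibitem{McCann}
R.~J.~McCann,
A convexity principle for interacting gases,
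\emph{Adv.\ Math.} {\bf 128} (1997).

\bibitem{San08}
T.~Sanders,
Appendix to ``Roth's theorem on progressions revisited'' by J.~Bourgain,
\emph{J.\ Anal.\ Math.} {\bf 104} (2008).

\bibitem{San12}
T.~Sanders,
On the Bogolyubov--Ruzsa lemma,
\emph{Anal.\ PDE} {\bf 5} (2012).

\bibitem{Schoen}
T.~Schoen,
Near optimal bounds in Freiman's theorem,
\emph{Duke Math.\ J.} {\bf 158} (2011).

\bibitem{TV}
T.~Tao and V.~Vu,
\emph{Additive Combinatorics},
Cambridge University Press, 2006.

\bibitem{Woodall}
D.~R.~Woodall,
A theorem on cubes,
\emph{Mathematika} {\bf 24} (1977).

\end{thebibliography}

\end{document}
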